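# Distinguishing group von Neumann algebras as operator spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the von Neumann algebra of an infinite Kazhdan group is not completely isomorphic to a completely complemented subspace of a free group factor. No positivity or weak\* continuity is assumed. In particular, a lattice in $\mathrm{Sp}(n,1)$, $n\ge2$, and the free group on two generators have von Neumann algebras which are isomorphic as Banach spaces but not as operator spaces.

The proof rests on two results. The first converts a completely bounded factorization into an asymptotic representation. The second shows that, after a projection of small trace is removed, an asymptotic representation of a Kazhdan group has a spectral gap in all bimodules at once.

## 1 Introduction

### 1.1 Background and the main application

Two operator spaces are *completely isomorphic* if there is a completely bounded (cb) linear bijection between them with cb inverse. For von Neumann algebras this is a much coarser relation than $*$-isomorphism. Christensen and Sinclair [7] showed that the injective ones with separable predual, apart from the subhomogeneous ones, are all completely isomorphic to $B(\ell^2)$. Arias [2] took up the non-injective case and showed that the free group factors $\mathrm{VN}(F_n)$, $n\ge 2$, form a single class. This class differs from that of $B(\ell^2)$, because injectivity is preserved by complete isomorphisms. That is a theorem of Haagerup, refining work of Christensen–Sinclair and of Pisier (see [21, Theorem 23.7] and [22, §1]).

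The Banach space structure remembers even less. Pisier [22, §1] showed that a non-nuclear QWEP von Neumann algebra with separable predual and the weak\* bounded approximation property is isomorphic to $B(\ell^2)$ as a Banach space. This covers $\mathrm{VN}(G)$ for every countable non-amenable group $G$ which is residually finite and weakly amenable.

These results leave open whether the algebras of such groups are also all completely isomorphic to each other. The natural test case consists of the lattices in rank one Lie groups. Property (T) [11] and the Cowling–Haagerup constant [12] separate the algebras of lattices in $\mathrm{Sp}(n,1)$ from free group factors up to $*$-isomorphism. However, the first argument uses positivity, while the second gives only a finite lower bound for the cb distance. To our knowledge, no two algebras in the class just described had been distinguished up to complete isomorphism.

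**Theorem 1.1.** *Let $\Gamma$ be a lattice in $\mathrm{Sp}(n,1)$, $n\ge2$. Let $\Lambda$ be the free group $F_m$, or a lattice in $\mathrm{SO}(m,1)$ or $\mathrm{SU}(m,1)$, where $m\ge2$. Then $\mathrm{VN}(\Gamma)$ and $\mathrm{VN}(\Lambda)$ are isomorphic as Banach spaces, but they are not completely isomorphic.*

The first assertion follows from Pisier's theorem. The second is an instance of a general obstruction, for which we need the following condition on a discrete group $\Lambda$.

> **(L)** The constant function $1$ is a pointwise limit of positive definite functions belonging to $\bigcup_{p<\infty}\ell^p(\Lambda)$.

Besides the groups $\Lambda$ in Theorem 1.1, this holds for finitely generated Coxeter groups and for groups acting properly and cocompactly on CAT(0) cube complexes. It passes to subgroups and to finite direct products.

**Theorem 1.2.** *Suppose that $\Gamma$ contains an infinite subgroup with property (T), and that $\Lambda$ satisfies* (L). *Then there are no cb maps*
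$$u:\mathrm{VN}(\Gamma)\to \mathrm{VN}(\Lambda),\qquad v:\mathrm{VN}(\Lambda)\to \mathrm{VN}(\Gamma)$$
*with $vu=\mathrm{id}$. If $\Lambda$ is also weakly amenable, the same holds for the reduced group $C^*$-algebras.*

Thus the theorem of Connes and Jones [11], that the factor of a Kazhdan group does not embed in a free group factor, has a counterpart in the isomorphic theory of operator spaces.

### 1.2 Where the difficulties lie

This subsection is informal, and the proofs do not depend on it.

Suppose that $u$ and $v$ exist. The Connes–Jones argument suggests composing them with a deformation of $\mathrm{VN}(\Lambda)$ and using property (T) to obtain uniform convergence. This fails for two reasons. Since $v$ need not be normal, the composite maps need not converge even pointwise. They are also merely cb, and for a weakly amenable group a uniformly cb net of finite rank maps can converge pointwise to the identity.

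Our first step is to recover multiplicativity by averaging, in the spirit of [8]. We obtain an asymptotic representation of $\Gamma$ in corners of matrix algebras over $\mathrm{VN}(\Lambda)$. This alone says nothing, since a residually finite group already has many representations in matrices. The useful point is that our asymptotic representation is implemented by *uniformly* cb maps on $C_r^*(\Gamma)$.

We then want to apply the deformation. Its speed of convergence on the $n$th approximation is not under our control, so the number of steps needed is unbounded. Each step of the usual rigidity argument loses a little mass at the places where the relations of $\Gamma$ fail, and these losses could add up to everything. Theorem 4.1 removes those places once and for all, in a way which almost central vectors cannot detect. Afterwards the rigidity argument can be iterated indefinitely.

Theorem 4.1 is closely related to Kun's expander decomposition for sofic approximations [16], and to its version for matrices due to Alekseev, Liu and Thom [1]. Like those authors, we use property (T) to improve an almost invariant element. We need arbitrary tracial algebras, and we obtain the required projection from a supersolution of a nonlinear Laplace equation. The closest earlier use of deformations that we know of is by Peterson [18], who studied property (T) subfactors with factorial relative commutant in ultraproducts of free group factors. Our final iteration combines Popa's idea of doubling a deformation parameter [23] with the use of tensor powers of $\ell^p$ representations, as in [24].

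### 1.3 Plan of the paper

Section 2 fixes notation and formulates a version of (L) for von Neumann algebras. Section 3 constructs the asymptotic representation. Section 4, which is independent of Section 3, proves the cutting theorem. Section 5 combines them to prove our main technical result, Theorem 5.1, and deduces Theorems 1.1 and 1.2. Section 6 lists some questions.

## 2 Preliminaries

### 2.1 Notation and standard tools

A *tracial* von Neumann algebra is one with a specified faithful normal tracial state $\tau$, and $\|x\|_2=\tau(x^*x)^{1/2}$. For a positive functional $\omega$ we write $\|x\|_\omega=\omega(x^*x)^{1/2}$. A *bimodule* is a Hilbert space with commuting normal unital left and right actions. We fix a free ultrafilter $\mathcal U$ on $\mathbb N$, along which all ultraproducts are taken. Background may be found in [5, 20].

We use two inequalities for a semifinite algebra $P$ with trace $\operatorname{Tr}$. Let $\zeta,\zeta'\in L^2(P)_+$. The first is the Powers–Størmer inequality
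$$\|\zeta-\zeta'\|_2^2\le\|\zeta^2-\zeta'^2\|_1.$$
The second is due to Connes [10, Section I]. Put $p_t=1_{(t,\infty)}(\zeta^2)$. Then for $y\in P$ and a unitary $w\in P$,
$$\int_0^\infty\|yp_t\|_2^2\,dt=\|y\zeta\|_2^2,\qquad \int_0^\infty\|[w,p_t]\|_2^2\,dt\le 2\|\zeta\|_2\,\|[w,\zeta]\|_2 .\tag{2.1}$$

A cb map $x:A\to B$ between $C^*$-algebras has the same cb norm as $a\mapsto x(a^*)^*$. Passing to opposite operator space structures on both sides also preserves cb norms (see [20, §2.10] or [6, §4.1]). Hence
$$\Big\|\sum_i x(a_i)\otimes (x(a_i)^*)^{\rm op}\Big\|_{\min}\le\|x\|_{cb}^2\,\Big\|\sum_i a_i\otimes (a_i^*)^{\rm op}\Big\|_{\min}.\tag{2.2}$$

The next lemma is what allows us to handle maps that are not normal.

**Lemma 2.1** (Pisier). *Let $P$ be semifinite, let $N$ be tracial, and let $W:P\to N$ be a complete contraction. For $y_1,\dots,y_l\in P$,*
$$\sum_i\|W(y_i)\|_2^2\le\Big\|\,\zeta\mapsto\sum_i y_i\zeta y_i^*\,\Big\|_{B(L^2(P))}.$$

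*Proof.* By [19, §2], the square root of the right-hand side is the norm of $(y_i)$ in the complex interpolation space, with parameter $1/2$, between the row and column norms on $P^l$. The map $W$ contracts both of these norms. So the corresponding operator for $(W(y_i))$ on $L^2(N)$ has no larger norm. Evaluate that operator in the vector state given by $1$. ∎

### 2.2 Property (T) and asymptotic representations

Until the end of the proof of Theorem 5.1, $\Gamma$ is an infinite group with property (T); see [3]. Write $\Gamma=\mathbb F/R$, where $\mathbb F$ is free of finite rank. Let $S\subset\mathbb F$ consist of the identity, the free generators and their inverses. Let $\mu$ be the uniform probability measure on $S$, and $\mu^m$ its $m$th convolution power. For $g\in\mathbb F$, we write $\lambda_g\in C_r^*(\Gamma)$ for the unitary attached to the image of $g$.

Let $\rho$ be a unitary representation of $\mathbb F$, and let $\Pi$ be the projection onto its fixed vectors. The vectors fixed by $R$ form a representation of $\Gamma$. Since $S$ contains the identity, property (T) gives a constant $0<\kappa<1$, independent of $\rho$, such that every $R$-fixed vector $\zeta$ satisfies
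$$\|\rho(\mu)^m\zeta-\Pi\zeta\|\le\kappa^m\|\zeta\|,\qquad \|\zeta-\Pi\zeta\|\le\frac1{1-\kappa}\max_{s\in S}\|\rho(s)\zeta-\zeta\|.\tag{2.3}$$

An *asymptotic representation* of $\Gamma$ in tracial algebras $Q_n$ is a sequence of homomorphisms $\pi_n:\mathbb F\to U(Q_n)$ such that $\|\pi_n(r)-1\|_2\to0$ for every $r\in R$.

### 2.3 A deformation property

Let $M$ be tracial. An $M$-bimodule $\mathcal H$ is *weakly coarse* if its two actions define a representation of $M\otimes_{\min}M^{\rm op}$.

For any $\mathcal H$, the commutant $\mathcal B$ of the right action is a semifinite algebra containing the left action. Thus $L^2(\mathcal B)$ is again an $M$-bimodule. We call it the *double* of $\mathcal H$ and denote it by $\mathcal H^{[1]}$. (It is the Connes tensor product $\mathcal H\otimes_M\overline{\mathcal H}$, although we do not need this description.) Put $\mathcal H^{[j+1]}=(\mathcal H^{[j]})^{[1]}$.

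**Definition 2.2.** We say that $M$ has *property* (D) if there is a net of $M$-bimodules $\mathcal H_\alpha$ with vectors $\xi_\alpha\in\mathcal H_\alpha$ such that:

(a) $\langle a\xi_\alpha,\xi_\alpha\rangle=\tau(a)$ and $\|a\xi_\alpha-\xi_\alpha a\|\to0$ for all $a\in M$;

(b) for each $\alpha$ there is some $j$ for which $\mathcal H_\alpha^{[j]}$ is weakly coarse.

**Lemma 2.3.** *If $\Lambda$ satisfies* (L), *then $M=\mathrm{VN}(\Lambda)$ has property* (D).

*Proof.* Given a unitary representation $(\sigma,K)$ of $\Lambda$, let $\mathcal H_\sigma=K\otimes\ell^2(\Lambda)$ with
$$\lambda_g(\xi\otimes\delta_k)\lambda_h=\sigma(g)\xi\otimes\delta_{gkh}.$$
This is an $M$-bimodule by Fell's absorption principle. Here $\mathcal B=B(K)\,\overline\otimes\,M$, so that $L^2(\mathcal B)=S_2(K)\otimes\ell^2(\Lambda)$. The unitary $x\otimes\delta_k\mapsto x\sigma(k)^{-1}\otimes\delta_k$ identifies $\mathcal H_\sigma^{[1]}$ with $\mathcal H_{\sigma\otimes\bar\sigma}$.

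Let $(\sigma,K,\Omega)$ be the GNS representation of a normalized positive definite function $\varphi\in\ell^p(\Lambda)$. Then $K$ has a total set of vectors whose diagonal coefficients lie in $\ell^p$. Passing from $\sigma$ to $\sigma\otimes\bar\sigma$ halves the exponent. After finitely many steps the exponent is at most $2$, and the representation is then contained in a multiple of the regular one [13, 13.8.6]. The associated bimodule is contained in a multiple of $L^2(M)\otimes L^2(M)$, which gives (b).

The vector $\xi=\Omega\otimes\delta_1$ induces $\tau$ for both actions, and $\|\lambda_g\xi-\xi\lambda_g\|^2=2-2\operatorname{Re}\varphi(g)$. Now let $\varphi\to1$ pointwise. Since $\|a\xi-\xi a\|\le2\|a\|_2$, condition (a) follows by density. ∎

Suppose that $\psi\ge0$ is a conditionally negative definite function on $\Lambda$, and that the sets $\{\psi\le t\}$ grow at most exponentially. Then the functions $e^{-\varepsilon\psi}$ verify (L). This accounts for the examples in the introduction. One uses word length for free groups [15] and Coxeter groups [4], combinatorial distance for cube complexes [17], and hyperbolic distance for discrete subgroups of $\mathrm{SO}(m,1)$ and $\mathrm{SU}(m,1)$ [14].

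## 3 Asymptotic representations from cb factorizations

Throughout this section, $A=C_r^*(\Gamma)$, $N=\mathrm{VN}(\Gamma)$, and $M$ is any tracial von Neumann algebra. We assume that there are maps
$$u:A\to M,\qquad v:M\to N,\qquad \|u\|_{cb}\le C,\quad \|v\|_{cb}\le1,\quad vu(a)=a\ \ (a\in A).\tag{3.1}$$

### 3.1 Averaging

We start with two elementary lemmas. The first holds for every group, amenable or not.

**Lemma 3.1.** *Let $f$ be a bounded function from a group $G$ to a Hilbert space. Given a finite set $Y\subset G$ and $\varepsilon>0$, there are $x\in G$ and a finitely supported probability measure $\nu$ on $G$ such that*
$$\Big\|\sum_w\nu(w)\big(f(wyx)-f(wy'x)\big)\Big\|\le\varepsilon\qquad(y,y'\in Y).$$

*Proof.* Put $f_\nu(x)=\sum_w\nu(w)f(wx)$ and $r=\inf_\nu\sup_x\|f_\nu(x)\|^2$. Given $\delta>0$, choose $\nu$ for which the supremum is at most $r+\delta$. The function $x\mapsto|Y|^{-1}\sum_{y\in Y}f_\nu(yx)$ is again of the form $f_{\nu'}$, so its squared norm is at least $r-\delta$ at some $x$. The vectors $f_\nu(yx)$, $y\in Y$, therefore have variance at most $2\delta$. Take $\delta=\varepsilon^2/(8|Y|)$. ∎

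Let $k\ge 2$, and let $K$ be a sesquilinear map from $M_k(A)\times M_k(A)$ to a vector space, conjugate-linear in the first variable. Define
$$K_{jl}(a,b)=\frac1k\sum_{i=1}^kK(e_{ij}\otimes a,\ e_{il}\otimes b)\qquad(a,b\in A).$$

**Lemma 3.2.** *Fix $a,b,c\in U(A)$ and put $\Delta_{jl}=K_{jl}(ca,cb)-K_{jl}(a,b)$. Each $\Delta_{11}-\Delta_{jj}$ is a finite linear combination of differences $K(w,w)-K(w',w')$ with $w,w'\in U(M_k(A))$. The unitaries and the coefficients do not depend on $K$.*

*Proof.* Let $\mathcal G\subset U(k)$ be a finite group acting irreducibly on $\mathbb C^k$. By the Schur orthogonality relations,
$$\frac1{|\mathcal G|}\sum_{g\in\mathcal G}K(gw,gw)=\frac1k\sum_{i,r}K(e_{ir}w,e_{ir}w)=\sum_{r,j,l}K_{jl}(w_{rj},w_{rl}).$$
Apply this to a unitary $w$ and to $\operatorname{diag}(c,1,\dots,1)w$, and subtract. This shows that
$$\sum_{j,l}\big[K_{jl}(cw_{1j},cw_{1l})-K_{jl}(w_{1j},w_{1l})\big]\tag{3.2}$$
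is a combination of the required kind.

Let $\alpha,\beta\in\mathbb R^k$ be orthonormal and let $|z|=1$. Multiplying $\operatorname{diag}(a,zb,1,\dots,1)$ on both sides by scalar orthogonal matrices, we obtain a unitary $w$ with $w_{1j}=(\alpha_ja+z\beta_jb)/\sqrt2$. Multiply (3.2) by $\bar z$ and average over the fourth roots of unity. The result is $\frac12\sum_{j,l}\alpha_j\beta_l\Delta_{jl}$. For $j\ne1$, take $\alpha,\beta$ to be $(e_1\pm e_j)/\sqrt2$ in both orders and add. This gives $\frac12(\Delta_{11}-\Delta_{jj})$. ∎

**Proposition 3.3.** *Let $E\subset\mathbb F$ be finite and non-empty, and let $\varepsilon>0$. There exist $d\in\mathbb N$, maps $V:A\to M_d(M)$ and $W:M_d(M)\to N$ with $\|V\|_{cb}\le C$ and $\|W\|_{cb}\le1$, and unitaries $t_g\in M_d(M)$, such that*
$$\|t_gV(\lambda_h)-V(\lambda_{gh})\|\le\varepsilon,\qquad\|WV(\lambda_h)-\lambda_h\|_2\le\varepsilon\qquad(g,h\in E).$$

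Note that the first estimate is in operator norm.

*Proof.* We apply $u$ and $v$ entrywise to matrices without changing notation. Put $\theta=\varepsilon^2/|E|$, and fix $k\ge2$ with $2C^2/k\le\theta/2$.

Give $M_k(N)$ its normalized trace. The factorization theorem for cb maps writes $v:M_k(M)\to B(L^2(M_k(N)))$ as $S_1^*\sigma(\cdot)S_2$, with $\sigma$ a $*$-representation and $S_1,S_2$ contractions. The vector $S_21$ therefore defines a positive functional $\phi$ on $M_k(M)$, of norm at most $1$, such that
$$\|v(y)\|_2^2\le\phi(y^*y)\qquad(y\in M_k(M)).\tag{3.3}$$

Given $x\in U(M_k(A))$ and a finitely supported probability measure $\nu$ on $U(M_k(A))$, put
$$K(y,y')=\sum_w\nu(w)\,u(wyx)^*u(wy'x)\in M_k(M).$$
Each triple $a,b,c\in\{\lambda_g:g\in E\}$ gives an element $r=\Delta_{11}-\frac1k\sum_j\Delta_{jj}$. Let $\gamma>0$. Apply Lemma 3.1 to the function $w\mapsto u(w)^*u(w)$, with values in the GNS space of $\phi$. By Lemma 3.2, we can choose $x$ and $\nu$ so that these finitely many elements satisfy $\sum_r\phi(r^*r)\le\gamma$. Let $q=1_{[0,\theta^2/4]}\big(\sum_r r^*r\big)$. Then
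$$\|rq\|\le\theta/2\ \text{ for each } r,\qquad\phi(1-q)\le4\gamma/\theta^2.$$

Consider the following columns over $M_k(A)$:
$$\mathbf c=\big(\sqrt{\nu(w)/k}\ we_{i1}\big)_{w,i},\qquad\mathbf c'=\big(\sqrt{\nu(w)/k}\ we_{ij}\big)_{w,i,j}.$$
They satisfy $\mathbf c^*\mathbf c=e_{11}$ and $\mathbf c'^*\mathbf c'=1$. We have
$$\sum_jK_{jj}(a,b)=u\big(\mathbf c'(1\otimes a)x\big)^*u\big(\mathbf c'(1\otimes b)x\big),$$
so $\|\sum_j\Delta_{jj}\|\le2C^2$. Hence
$$\|q\Delta_{11}q\|\le\theta.\tag{3.4}$$

For $a\in A$, and for $y$ a column over $M_k(M)$ of the same length as $\mathbf c$, define
$$V_0(a)=u\big(\mathbf c(1\otimes a)x\big),\qquad V(a)=V_0(a)q,\qquad W(y)=\big[\mathbf c^*v(y)x^*\big]_{11}.$$
Then $\|V\|_{cb}\le\|V_0\|_{cb}\le C$ and $\|W\|_{cb}\le1$. Also $WV_0(a)=a$ and $V_0(a)^*V_0(b)=K_{11}(a,b)$. By (3.3) we have $\|W(y)\|_2^2\le k\,\phi(y^*y)$, and so
$$\|WV(\lambda_h)-\lambda_h\|_2^2\le kC^2\phi(1-q)\le4kC^2\gamma/\theta^2 .$$
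This is at most $\varepsilon^2$ for a suitable $\gamma$, which we were free to choose after $k$.

Finally, fix $g\in E$ and form the block rows $X=(V(\lambda_h))_{h\in E}$ and $X'=(V(\lambda_{gh}))_{h\in E}$. By (3.4),
$$\|X^*X-X'^*X'\|\le|E|\theta=\varepsilon^2,$$
and hence $\big\||X|-|X'|\big\|\le\varepsilon$. Pad all the matrices with zeros so that they lie in a single algebra $M_d(M)$, and precompose $W$ with the corresponding truncation. Since $M_d(M)$ is finite, there are polar decompositions $X=w|X|$ and $X'=w'|X'|$ with $w,w'$ unitary. Then $t_g=w'w^*$ satisfies $\|t_gX-X'\|\le\varepsilon$. ∎

### 3.2 Passing to a corner

**Proposition 3.4.** *There are non-zero corners $Q_n=p_nM_{d_n}(M)p_n$, with their normalized traces, an asymptotic representation $\pi_n:\mathbb F\to U(Q_n)$, and maps $x_n:A\to Q_n$, such that*
$$\sup_n\|x_n\|_{cb}<\infty,\qquad\|x_n(\lambda_g)-\pi_n(g)\|_2\to0\quad(g\in\mathbb F).$$

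*Proof.* Apply Proposition 3.3 with $E$ increasing to $\mathbb F$ and $\varepsilon\to0$. We obtain algebras $P_n=M_{d_n}(M)$ and maps $V_n,W_n$. The unitaries attached to the free generators define homomorphisms $t_n:\mathbb F\to U(P_n)$. Induction on the length of $g$ gives
$$\|t_n(g)V_n(\lambda_h)-V_n(\lambda_{gh})\|\to0\qquad(g,h\in\mathbb F).\tag{3.5}$$
Write $a_n=V_n(1)$.

*Step 1: an invariant vector.* Fix $m$ with $C^2\kappa^m<1$. Apply Lemma 2.1 to $W_n$ and the elements $\mu^m(g)^{1/2}V_n(\lambda_g)$. This gives unit vectors $\beta_n\in L^2(P_n)$ with
$$\liminf_n\Big\|\sum_g\mu^m(g)\,V_n(\lambda_g)\beta_nV_n(\lambda_g)^*\Big\|_2\ge1.$$
Let $\rho$ be the representation of $\mathbb F$ on the Hilbert space ultraproduct of the $L^2(P_n)$, given by conjugation with $t_n$. Put $\zeta^0=(a_n\beta_na_n^*)$. By (3.5),
$$\rho(g)\zeta^0=\big(V_n(\lambda_g)\beta_nV_n(\lambda_g)^*\big).$$
Thus $\zeta^0$ is $R$-fixed, $\|\zeta^0\|\le C^2$ and $\|\rho(\mu)^m\zeta^0\|\ge1$. By (2.3), $\zeta:=\Pi\zeta^0\ne0$.

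Each $\beta_n$ is a combination, with coefficients $\pm1,\pm i$, of four positive vectors of norm at most $1$. Replacing it by one of these, we may assume that $\beta_n\ge0$ and still have $\zeta\neq0$.

Since $\zeta=\lim_j\rho(\mu)^j\zeta^0$, it has a representative $(\zeta_n)$ with $\zeta_n\ge0$. By (3.5), each $\rho(g)\zeta^0$ is fixed by *left* multiplication with $(t_n(r))$ for $r\in R$, so the same is true of $\zeta$. Also $\|\zeta\|^2=\langle\zeta^0,\zeta\rangle\le C\lim_{\mathcal U}\|a_n^*\zeta_n\|_2$. In summary, there is $c>0$ such that, for all $s\in S$ and $r\in R$,
$$\lim_{\mathcal U}\|[t_n(s),\zeta_n]\|_2=0,\qquad\lim_{\mathcal U}\|(t_n(r)-1)\zeta_n\|_2=0,\qquad\lim_{\mathcal U}\|a_n^*\zeta_n\|_2^2=2c\|\zeta\|^2 .$$

*Step 2: an almost invariant projection.* Given a finite set $R_0\subset R$ and a projection $p\in P_n$, put
$$\operatorname{err}(p)=\sum_{s\in S}\|[t_n(s),p]\|_2^2+\sum_{r\in R_0}\|(t_n(r)-1)p\|_2^2 .$$
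Let $\varepsilon>0$. Integrating over the spectral projections of $\zeta_n$ and using (2.1), we see that for $\mathcal U$-almost all $n$ one of them satisfies
$$\|a_n^*p\|_2^2>c\|p\|_2^2+\varepsilon^{-1}\operatorname{err}(p).$$
Such a $p$ is non-zero, and $\operatorname{err}(p)\le\varepsilon C^2\|p\|_2^2$.

Let $R_0$ increase to $R$, let $\varepsilon\to0$, and pass to a subsequence. We obtain projections $p_n\in P_n$. Let $(\mathcal Q,\tau)$ be the tracial ultraproduct of the corners $p_nP_np_n$. Then $\pi(g)=(p_nt_n(g)p_n)$ defines a homomorphism $\mathbb F\to U(\mathcal Q)$ which is trivial on $R$. The positive element $b=(p_na_na_n^*p_n)$ satisfies $\tau(b)\ge c$.

The maps $y_n(a)=p_nV_n(a)a_n^*p_n$ have cb norm at most $C^2$. By (3.5), the map $y=(y_n):A\to\mathcal Q$ satisfies $y(\lambda_g)=\pi(g)b$.

*Step 3: removing $b$.* For a finitely supported probability measure $\nu$ on $\mathbb F$, put $b_\nu=\sum_h\nu(h)\pi(h)b\pi(h)^*$. Let $b_0$ be the element of least $\|\cdot\|_2$-norm in the closure of these averages. It is positive, commutes with $\pi(\mathbb F)$, and has trace at least $c$. Hence $q=1_{(c/2,\infty)}(b_0)$ is a non-zero projection commuting with $\pi(\mathbb F)$. Let $f$ be the inverse of $b_0q$ in $q\mathcal Qq$, so that $\|f\|\le2/c$. Define
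$$x_\nu(a)=\sum_h\nu(h)\,q\,y(a\lambda_h)\pi(h)^*f .$$
Then $x_\nu(\lambda_g)=q\pi(g)b_\nu f$, so that
$$\|x_\nu(\lambda_g)-\pi(g)q\|_2\le(2/c)\,\|b_\nu-b_0\|_2\qquad(g\in\mathbb F).$$

Lift $q$ to projections $q_n\le p_n$. For each free generator $s$, lift $\pi(s)q$ to unitaries in $q_nP_nq_n$. Lift $f$ and the $\pi(h)$ without increasing norms. The formula for $x_\nu$ then gives coordinate maps $A\to q_nP_nq_n$ of cb norm at most $2C^2/c$, a bound independent of $\nu$.

Given finitely many elements of $\mathbb F$ and a tolerance, choose first $\nu$ and then a coordinate $n$ to meet that tolerance. Renormalizing the trace is harmless because $\tau(q)>0$. Doing this for an exhausting sequence of finite sets, with tolerances tending to $0$, proves the proposition. ∎

## 4 Cutting down an asymptotic representation

Let $\pi_n:\mathbb F\to U(Q_n)$ be an asymptotic representation in arbitrary tracial algebras $(Q_n,\tau_n)$. Call a bounded sequence of normal positive functionals $\omega_n$ on $Q_n$ *invariant* if
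$$\lim_{\mathcal U}\|\omega_n\circ\operatorname{Ad}\pi_n(s)-\omega_n\|=0\qquad(s\in S).$$
Such functionals may be concentrated on projections of very small trace.

**Theorem 4.1.** *For each $j\in\mathbb N$, let $(z_{j,n})_n$ be a bounded sequence with $z_{j,n}\in Q_n$ and $\|z_{j,n}\|_2\to0$. Let $\eta>0$. Then there are projections $e_n\in Q_n$ such that:*

(i) *$\tau_n(e_n)\to1$;*

(ii) *$\|z_{j,n}e_n\|\to0$ in operator norm, for every $j$;*

(iii) *$\lim_{\mathcal U}\|[\pi_n(s),e_n]\|_{\omega_n}\le\eta$ for every $s\in S$ and every invariant sequence of states $(\omega_n)$.*

Chebyshev's inequality would give (i) and (ii). To obtain (iii) as well, we take $e_n$ to be a spectral projection of a supersolution. The use of supersolutions to prove inequalities of Hardy type is classical.

### 4.1 A supersolution

Let $f:[1,\infty)\to\mathbb R$ be the continuous function which is linear on $[1,3/2]$ and on $[3/2,2]$, with
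$$f(1)=0,\qquad f(3/2)=20,\qquad f=-1\ \text{ on }[2,5],\qquad f(t)=t-6\ \text{ for }t\ge5 .$$
It is Lipschitz, and $-1\le f(t)\le20t$. Its primitive $F(t)=\int_1^tf$ is positive for $t>1$, and satisfies
$$c_1(t-1)^2\le F(t)\le c_2(t-1)^2$$
for some absolute constants $c_1,c_2>0$.

**Lemma 4.2.** *Let $(Q,\tau)$ be tracial, let $\pi:\mathbb F\to U(Q)$ be a homomorphism, and put $T=|S|^{-1}\sum_{s\in S}\operatorname{Ad}\pi(s)$. Given $D\in Q_+$ and $0<\delta\le1/2$, there is $h\in L^2(Q)$ such that*
$$h\ge1+D,\qquad Th\le h+\delta f(h),\qquad\|h-1\|_2^2\le\frac{1+c_2}{c_1\delta}\,\|D\|_2^2 .$$

*Proof.* The operator $T$ is a self-adjoint contraction on $L^2(Q)$, and $T1=1$. For $h\in L^2(Q)$ with $h\ge1$, put
$$\Psi(h)=\tfrac12\langle h-Th,h\rangle+\delta\,\tau(F(h)).$$
Then $\Psi(h)\ge c_1\delta\|h-1\|_2^2$ and $\Psi(1+D)\le(1+c_2)\|D\|_2^2$.

Integrate the scalar Taylor estimate for $F$ against the joint spectral measure, at the vector $1$, of left multiplication by $h'$ and right multiplication by $h$. This gives
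$$\big|\tau(F(h'))-\tau(F(h))-\tau\big(f(h)(h'-h)\big)\big|\le\tfrac12\operatorname{Lip}(f)\,\|h'-h\|_2^2 .$$
So $\Psi$ is continuous and differentiable, with gradient $h-Th+\delta f(h)$.

Consider the set of $h\in L^2(Q)$ with $h\ge1+D$ and $\Psi(h)\le\Psi(1+D)$. All its members satisfy the required norm estimate. Order it by declaring $h\preceq h'$ if $h\le h'$ and $\Psi(h')\le\Psi(h)$. For $0\le h\le h'$ we have
$$\|h'-h\|_2^2\le\|h'\|_2^2-\|h\|_2^2,$$
so every chain converges in $L^2(Q)$, and its limit is an upper bound. By Zorn's lemma there is a maximal element $h$.

Maximality gives $\Psi(h+tb)\ge\Psi(h)$ for all $b\in L^2(Q)_+$ and $t>0$. Hence $\langle h-Th+\delta f(h),b\rangle\ge0$ for all such $b$, which is the remaining assertion. ∎

### 4.2 Proof of Theorem 4.1

Add the sequences $(\pi_n(r)-1)_n$, for $r\in R$, to the list of sequences $(z_{j,n})_n$. Choose $m_n\to\infty$ so slowly that
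$$D_n=m_n\sum_{j\le m_n}z_{j,n}^*z_{j,n}$$
satisfies $\|D_n\|_2\to0$. Fix $0<\delta\le1/2$, to be specified at the end. Let $h_n$ be given by Lemma 4.2, and put
$$e_n=1_{[1,3]}(h_n).$$
Since $\|h_n-1\|_2\to0$, (i) holds. Since $D_n\le h_n-1$, we have
$$\|z_{j,n}1_{[1,5]}(h_n)\|^2\le4/m_n\qquad(j\le m_n),\tag{4.1}$$
which gives (ii). It remains to prove (iii). We often suppress the index $n$.

*Step 1: continuous functions of $h$ almost commute with $\pi$.* Fix $t\ge0$. Write $\mathbb E$ for the average over $s\in S$, and put
$$h_s=\pi(s)h\pi(s)^*,\quad G=(h+t)^{-1},\quad G_s=(h_s+t)^{-1},\quad\bar G=(Th+t)^{-1}.$$
We compute in the algebra of operators affiliated with $Q$. Since $h_s+t\ge1$,
$$\mathbb E\,(G_s-\bar G)^2\le\mathbb E\,(G_s-\bar G)(h_s+t)(G_s-\bar G)=TG-\bar G .$$
Inversion reverses order, so $\bar G\ge(h+t+\delta f(h))^{-1}$. Therefore
$$\mathbb E\,(G_s-\bar G)^2\le TG-G+\delta g_t(h),\qquad\text{where}\quad g_t(x)=\frac{f(x)}{(x+t)(x+t+\delta f(x))}.$$
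Here $|g_t|\le40$ on $[1,\infty)$, and $g_0\le-1/25$ on $[2,5]$.

Let $(\omega_n)$ be any invariant sequence. Since $\|G\|\le1$, we have $\lim_{\mathcal U}\omega(TG-G)=0$. Hence
$$0\le\lim_{\mathcal U}\mathbb E\,\|G_s-\bar G\|_\omega^2\le\delta\lim_{\mathcal U}\omega(g_t(h)).\tag{4.2}$$

Now suppose that the $\omega_n$ are states. The identity belongs to $S$, so $G$ is one of the $G_s$. Thus
$$\lim_{\mathcal U}\|[\pi(s),G]\|_\omega=\lim_{\mathcal U}\|G-G_{s^{-1}}\|_\omega\le2(40|S|\delta)^{1/2}.$$
The functions $x\mapsto(x+t)^{-1}$, $t\ge0$, span a dense subspace of $C_0[1,\infty)$. Consequently, for each $\psi\in C_0[1,\infty)$,
$$\lim_{\mathcal U}\|[\pi(s),\psi(h)]\|_\omega\le\theta_\psi(\delta),\tag{4.3}$$
where $\theta_\psi(\delta)$ depends only on $\psi$, $\delta$ and $|S|$, and tends to $0$ with $\delta$.

*Step 2: invariant states give little mass to $3\le h\le4$.* Fix a continuous function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[3,4]$ and supported in $[2,5]$. Let $\xi_n\in L^2(Q_n)_+$ be the square root of the density of $\omega_n$. Put
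$$y_n=\chi(h_n)\xi_n,\qquad\zeta_n=(y_ny_n^*)^{1/2}.$$
Let $\rho$ be the conjugation representation of $\mathbb F$ on the Hilbert space ultraproduct of the $L^2(Q_n)$.

By the Powers–Størmer inequality, $\xi=(\xi_n)$ is fixed by $\rho$. So (4.3) gives $\|\rho(s)y-y\|\le\theta_\chi(\delta)$. A second use of that inequality gives
$$\|\rho(s)\zeta-\zeta\|^2\le2\theta_\chi(\delta).$$

Each $\zeta_n$ is supported, on both sides, under $1_{[2,5]}(h_n)$. By (4.1), the vector $\zeta$ is $R$-fixed. Hence (2.3) applies, and $\zeta'=\Pi\zeta$ satisfies
$$\|\zeta-\zeta'\|\le\beta(\delta):=(2\theta_\chi(\delta))^{1/2}/(1-\kappa),\qquad\|\zeta'\|\le\|\zeta\|\le1.$$
Because $\zeta'$ is fixed, the functionals $\langle\,\cdot\,\zeta_n',\zeta_n'\rangle$ form an invariant sequence. Applying (4.2) to them with $t=0$, we get
$$0\le\lim_{\mathcal U}\langle g_0(h)\zeta_n',\zeta_n'\rangle\le\lim_{\mathcal U}\langle g_0(h)\zeta_n,\zeta_n\rangle+80\beta(\delta)\le-\tfrac1{25}\|\zeta\|^2+80\beta(\delta).$$
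It follows that
$$\lim_{\mathcal U}\omega(\chi(h)^2)=\|\zeta\|^2\le2000\,\beta(\delta).\tag{4.4}$$

*Step 3: the sharp cut.* Let $\psi$ be equal to $1$ on $[1,3]$, equal to $0$ on $[4,\infty)$, and linear in between. Then $(e-\psi(h))^2\le\chi(h)^2$. We have
$$\|[\pi(s),e]\|_\omega\le\|[\pi(s),\psi(h)]\|_\omega+\|e-\psi(h)\|_\omega+\|(e-\psi(h))\pi(s)\|_\omega .$$
By invariance, the last two terms have the same limit. So (4.3) and (4.4) yield
$$\lim_{\mathcal U}\|[\pi(s),e]\|_\omega\le\theta_\psi(\delta)+2\big(2000\,\beta(\delta)\big)^{1/2}.$$
The right-hand side does not depend on $(\omega_n)$, and it is at most $\eta$ when $\delta$ is small enough. ∎

## 5 The obstruction to factorization

We can now prove the main technical result.

**Theorem 5.1.** *Let $\Gamma$ be an infinite group with property (T), and let $M$ be a tracial von Neumann algebra with property* (D). *Then the inclusion $C_r^*(\Gamma)\to\mathrm{VN}(\Gamma)$ does not factor through $M$ by cb maps.*

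*Proof.* Suppose that it does. After rescaling we have (3.1). Take $Q_n=p_nM_{d_n}(M)p_n$, $\pi_n$ and $x_n$ from Proposition 3.4, and put
$$C'=\sup_n\|x_n\|_{cb},\qquad c=(1-\kappa)/2,\qquad\eta=c^2/10.$$
Theorem 4.1 gives projections $e_n\in Q_n$ which satisfy (i) and (iii) for this $\eta$, and for which
$$\|(\pi_n(r)-p_n)e_n\|\to0\quad(r\in R),\qquad\|(x_n(\lambda_g)-\pi_n(g))e_n\|\to0\quad(g\in\mathbb F).\tag{5.1}$$

For an $M$-bimodule $\mathcal H$, the Hilbert space $M_d(\mathcal H)$ of $d\times d$ matrices over $\mathcal H$ is an $M_d(M)$-bimodule. In particular $p_nM_{d_n}(\mathcal H)p_n$ is a $Q_n$-bimodule. Define
$$\operatorname{def}_n(\mathcal H)=\inf\Big\{\max_{s\in S}\|\pi_n(s)\xi-\xi\pi_n(s)\|\ :\ \xi\in e_nM_{d_n}(\mathcal H)e_n,\ \|\xi\|=1\Big\},$$
with $\inf\emptyset=\infty$.

We will use the following observation twice. Let $\mathcal H_n$ be $M$-bimodules, and let $\rho$ be the conjugation representation of $\mathbb F$ on the ultraproduct of the spaces $p_nM_{d_n}(\mathcal H_n)p_n$. Let $\xi=(\xi_n)$ be given by unit vectors with $\xi_n=e_n\xi_ne_n$. By (5.1), $\xi$ is $R$-fixed. So (2.3) gives
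$$\max_{s\in S}\|\rho(s)\xi-\xi\|\le c\quad\Longrightarrow\quad\|\xi-\Pi\xi\|\le1/2.\tag{5.2}$$

*Step 1: for $\mathcal U$-almost all $n$, every bimodule $\mathcal H$ with $\operatorname{def}_n(\mathcal H)\le c$ satisfies $\operatorname{def}_n(\mathcal H)\le5\eta$.*

Otherwise, choose a counterexample $\mathcal H_n$ for $\mathcal U$-almost all $n$. There is then a vector $\xi$ as above to which (5.2) applies. Put $\xi'=\Pi\xi$ and $\xi''=(e_n\xi_n'e_n)$. Compression by $e_n$ is a contraction fixing $\xi$, so $\|\xi''\|\ge1/2$.

Since $\xi'$ is fixed by $\rho$, its left and right vector functionals on $Q_n$ form invariant sequences. Their norms tend to $\|\xi'\|^2\le1$. Applying Theorem 4.1(iii) to both of them, after normalization, gives
$$\|\rho(s)\xi''-\xi''\|\le\lim_{\mathcal U}\Big(\|[\pi_n(s),e_n]\xi_n'\|+\|\xi_n'[\pi_n(s),e_n]^*\|\Big)\le2\eta .$$
Hence $\lim_{\mathcal U}\operatorname{def}_n(\mathcal H_n)\le4\eta$, a contradiction.

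*Step 2: for all $n$ and $\mathcal H$, we have $\operatorname{def}_n(\mathcal H^{[1]})^2\le2\operatorname{def}_n(\mathcal H)$.*

Drop the index $n$, and let $\mathcal B$ be the commutant of the right action on $\mathcal H$. The algebra $M_d(\mathcal B)$ acts on the left of $M_d(\mathcal H)$, commuting with the right action of $M_d(M)$. A unit vector $\xi=e\xi e$ defines a normal state $\omega_\xi$ on $M_d(\mathcal B)$, supported under $e$. The square root $\zeta$ of its density is a unit vector in $eM_d(\mathcal H^{[1]})e$.

We have $\omega_{\xi\pi(s)}=\omega_\xi$, while $\omega_{\pi(s)\xi}$ has density $(\pi(s)\zeta\pi(s)^*)^2$. By the Powers–Størmer inequality,
$$\|\pi(s)\zeta-\zeta\pi(s)\|^2\le\|\omega_{\pi(s)\xi}-\omega_{\xi\pi(s)}\|\le2\|\pi(s)\xi-\xi\pi(s)\|.$$

*Step 3: for $\mathcal U$-almost all $n$, there is a weakly coarse bimodule $\mathcal K_n$ with $\operatorname{def}_n(\mathcal K_n)\le c$.*

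Fix $n$ for which Step 1 holds and $2\|p_n-e_n\|_2<c\|e_n\|_2$. Let $(\mathcal H_\alpha,\xi_\alpha)$ be as in Definition 2.2, and put $\Xi_\alpha=\operatorname{diag}(\xi_\alpha,\dots,\xi_\alpha)\in M_{d_n}(\mathcal H_\alpha)$. These vectors induce the trace of $M_{d_n}(M)$, and they asymptotically commute with each of its elements. Testing with $e_n\Xi_\alpha e_n$ gives
$$\limsup_\alpha\operatorname{def}_n(\mathcal H_\alpha)\le\max_{s\in S}\frac{\|[\pi_n(s),e_n]\|_2}{\|e_n\|_2}<c .$$
Choose $\alpha$ with $\operatorname{def}_n(\mathcal H_\alpha)\le c$. By Steps 1 and 2, for every $\mathcal H$,
$$\operatorname{def}_n(\mathcal H)\le c\quad\Longrightarrow\quad\operatorname{def}_n(\mathcal H^{[1]})\le(10\eta)^{1/2}=c .$$
So $\operatorname{def}_n(\mathcal H_\alpha^{[j]})\le c$ for all $j$, and one of these bimodules is weakly coarse.

*Step 4: the contradiction.*

Apply (5.2) to the bimodules $\mathcal K_n$. We obtain unit vectors $\xi_n=e_n\xi_ne_n$ such that
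$$\|\rho(\mu)^m\xi\|\ge\|\Pi\xi\|\ge1/2\qquad\text{for every }m.$$
By (5.1), $\rho(g)\xi=\big(x_n(\lambda_g)\xi_nx_n(\lambda_g)^*\big)$. Each $M_{d_n}(\mathcal K_n)$ is a weakly coarse $M_{d_n}(M)$-bimodule, so (2.2) gives
$$\frac12\le\lim_{\mathcal U}\Big\|\sum_g\mu^m(g)\,x_n(\lambda_g)\otimes(x_n(\lambda_g)^*)^{\rm op}\Big\|_{\min}\le C'^2\Big\|\sum_g\mu^m(g)\,\lambda_g\otimes(\lambda_g^*)^{\rm op}\Big\|_{\min}.$$
The last norm is that of $(\lambda\otimes\bar\lambda)(\mu)^m$. As $\Gamma$ is infinite, $\lambda\otimes\bar\lambda$ has no non-zero fixed vector, so this norm is at most $\kappa^m$ by (2.3). Thus $1/2\le C'^2\kappa^m$ for all $m$, which is impossible. ∎

*Proof of Theorem 1.2.* Let $\Gamma_0\le\Gamma$ be an infinite Kazhdan subgroup. Suppose that $u$ and $v$ exist. Restrict $u$ to $C_r^*(\Gamma_0)$, and compose $v$ with the conditional expectation onto $\mathrm{VN}(\Gamma_0)$. The resulting factorization contradicts Lemma 2.3 and Theorem 5.1.

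Now suppose that $\Lambda$ is weakly amenable, and that $u,v$ factor the identity of $C_r^*(\Gamma)$ through $C_r^*(\Lambda)$. There is a uniformly cb net of finitely supported Fourier multipliers $m_i:\mathrm{VN}(\Lambda)\to C_r^*(\Lambda)$ which converges to the identity pointwise in norm on $C_r^*(\Lambda)$. A point-weak\* cluster point of $(v\circ m_i)$ is a cb map $\mathrm{VN}(\Lambda)\to\mathrm{VN}(\Gamma)$ extending $v$. The preceding argument now applies. ∎

*Proof of Theorem 1.1.* The group $\Gamma$ is infinite and has property (T) [3], and $\Lambda$ satisfies (L). By Theorem 1.2, the two algebras are not completely isomorphic.

Both groups are finitely generated and linear, hence residually finite, so their von Neumann algebras are QWEP. Both are weakly amenable [9, 12] and non-amenable, so these algebras have the weak\* bounded approximation property and are not nuclear. By [22, §1], each is isomorphic to $B(\ell^2)$ as a Banach space. ∎

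## 6 Some questions for future work

Theorem 1.2 separates two large families of algebras, but it gives no classification within either of them.

**Question 1.** Are $\mathrm{VN}(F_2)$ and $\mathrm{VN}(F_2\times F_2)$ completely isomorphic?

Both algebras have property (D), so a negative answer would require a different obstruction.

**Question 2.** Can lattices in $\mathrm{Sp}(n,1)$ and $\mathrm{Sp}(n',1)$, with $n>n'\ge2$, have completely isomorphic von Neumann algebras?

Finally, condition (L) implies the Haagerup property. We used the $\ell^p$ hypothesis to ensure that repeated doubling eventually produces a weakly coarse bimodule.

**Question 3.** Does Theorem 1.2 hold for every group $\Lambda$ with the Haagerup property?
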